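\documentclass[11pt,leqno]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\title[Rigidity of $L^p$ bounded wave operators]{On the rigidity of $L^p$ bounded wave operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-\Delta_g+V$ be a Schr\"odinger operator in dimension $n$, and let $H_0=-\Delta$ on $\R^n$. We show that if a wave operator, or any other operator intertwining $H_0$ with the positive part of $H$, is bounded on $L^p$ for one $p>2$, then the metric is flat, obstacles have flat boundary wherever they are smooth, and the potential is of at most inverse-square size wherever it does not average out. The conclusions on the metric and the boundary persist if a small loss of derivatives is allowed. The method also applies to compact manifolds. If the Laplacians of two closed analytic manifolds are similar on $L^p$ for one $p\neq2$, $1<p<\infty$, then the manifolds are locally isometric. Two bounded Euclidean domains with connected analytic boundaries and this property are congruent.
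\end{abstract}

\maketitle

\section{Introduction}

Let $H=-\Delta_g+V$ be a Schr\"odinger operator on a smooth Riemannian manifold $(M,g)$ of dimension $n$, and let $H_0=-\Delta$ on $\R^n$. We assume only that $V$ is real and locally bounded, and that $H$ is a self-adjoint extension of the operator defined on $C_c^\infty(M)$. The manifold need not be complete, so exterior domains and Coulomb singularities are included. For short-range perturbations of $H_0$, the wave operators
$$W_\pm v=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}v$$
map $L^2(\R^n)$ onto the absolutely continuous subspace of $H$, and
\begin{equation}\label{eq:inter}
f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*.
\end{equation}
To carry a free $L^a\to L^b$ estimate over to $H$ by \eqref{eq:inter}, one needs $W_\pm$ to be bounded on $L^b$ and $L^{a'}$. Necessarily $a\le b$, so one of these exponents exceeds two unless $a=b=2$. The basic question is therefore for which $H$ the wave operators are bounded on $L^p$ for some $p>2$.

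Sufficient conditions have been studied since the work of Yajima, \cite{Y1}; see \cite{Wed,DF} for $n=1$ and \cite{BS} for $n=3$. In two dimensions, boundedness for $1<p<\infty$ was proved in \cite{Y2,JY} when zero energy is regular, and by Erdo\u{g}an, Goldberg and Green, \cite{EGG}, when there is only an s-wave resonance or only an eigenvalue at zero. Yajima, \cite{Y3}, then showed that for rapidly decaying $V$ the only obstruction is a p-wave resonance, which rules out every $p>2$. The endpoints were settled by Cheng, Miao and Yao, \cite{CMY}. Inverse-square and Aharonov--Bohm potentials are treated in \cite{MSZ,DGZ}. In all of these works the metric is Euclidean, and the potential decays at least at the scaling-critical rate.

Less is known about necessary conditions. Rough potentials can destroy the $L^p$ bounds in high dimensions, \cite{EGG2}. On the line, Hoshiya and Taira, \cite{HT}, recently considered smooth potentials obeying symbol estimates of order $-\mu$. They showed that the Isozaki--Kitada wave operators are unbounded for $p\ne2$ if $\int_0^xV$ is unbounded, or if $-V\gtrsim\la x\ra^{-\mu}$ with $0<\mu<2$. They raised the possibility that repulsive potentials with $1<\mu<2$ behave better.

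Such results concern a particular operator. Any operator satisfying \eqref{eq:inter} would serve the applications equally well, and there are many, since $W_\pm$ can be composed with any unitary that commutes with $H_0$. We treat all of them at once.

\begin{defin}
A bounded operator $U:L^2(\R^n)\to L^2(M)$ is an intertwining operator for $H$ if $e^{itH}U=Ue^{itH_0}$ for all $t$, and its range contains the range of $\mathbf 1_{(0,\infty)}(H)$.
\end{defin}

Complete wave operators, modified or not, are examples whenever the positive spectrum of $H$ is absolutely continuous. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $U$ be an intertwining operator for $H$, let $2<p\le\infty$, and put $c_n=(2n+8)^{-1}(n+3)^{-2}$. Assume that $U(1-\Delta)^{-s/2}$ is bounded from $L^p(\R^n)$ to $L^p(M)$ for some $0\le s<c_n(\frac12-\frac1p)$.
\begin{enumerate}[i)]
\item The metric $g$ is flat.
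\item Suppose that $M$ is an open subset of Euclidean space, $V$ is bounded, and $H$ carries Dirichlet or Neumann conditions. Then the second fundamental form of $\partial M$ vanishes at every point near which $M$ is one side of a smooth hypersurface.
\item Suppose that $M$ is an open subset of Euclidean space and $s=0$. For each $\delta>0$ there is $C_\delta$ such that, for every closed ball $B\subset M$ of radius $R$,
$$
\Big|\frac1{|B|}\int_BV\Big|\ge\delta\|V\|_{L^\infty(B)}
\quad\text{implies}\quad \|V\|_{L^\infty(B)}\le C_\delta R^{-2}.
$$
\end{enumerate}
\end{theorem}

Thus no intertwining operator is bounded on $L^p$, $p>2$, outside a smooth compact obstacle in dimension $n\ge2$. The same holds in every dimension if $\pm V(x)\approx|x|^{-\mu}$ for large $x$ in some open cone, with $\mu<2$. No smoothness of $V$ is required. This covers both Coulomb Hamiltonians, and answers the question in \cite{HT} in the negative for $p>2$. The exponent $2$ is sharp, since the wave operators for $-\Delta+a|x|^{-2}$ with $a>0$, $n\geq2$ are bounded for $1<p<\infty$, \cite{MSZ}. In the plane we obtain a classification.

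\begin{corollary}\label{cor:plane}
Let $H=-\Delta_g+V$ on $\R^2$, where $g$ is smooth and Euclidean outside a compact set, and $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>10$. The following are equivalent: $W_\pm$ are bounded on $L^p$ for some $p>2$; they are bounded for all $1<p<\infty$; the metric is flat and $H$ has no p-wave resonance.
\end{corollary}

The method also compares two Laplacians neither of which is free. We say that $M$ and $N$ are \emph{$L^p$-similar} if there is a Banach space isomorphism $S:L^p(M)\to L^p(N)$ with $Se^{t\Delta_M}=e^{t\Delta_N}S$ for all $t>0$. For closed manifolds, or bounded domains with Dirichlet conditions, $L^2$-similar means isospectral. For other exponents much more is determined.

\begin{theorem}\label{thm:compact}
Let $M$ and $N$ be $L^p$-similar for some $1<p<\infty$, $p\ne2$.
\begin{enumerate}[i)]
\item Suppose that $M$ and $N$ are closed and connected. For each $x\in M$ there is $y\in N$ such that the two metrics have the same Taylor series in suitable normal coordinates at $x$ and $y$. If both are real analytic, their universal covers are isometric. If in addition the curvature is negative, they have a common finite Riemannian cover.
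\item If $M$ and $N$ are bounded domains in $\R^n$, $n\ge2$, with connected real analytic boundaries, then they are congruent.
\end{enumerate}
\end{theorem}

Part i) is false for $p=2$, \cite{Sch}. Transplantation, \cite{Ber}, shows that Sunada's isospectral manifolds, \cite{Sun}, and the polygons of Gordon, Webb and Wolpert, \cite{GWW}, are $L^p$-similar for every $p$. So one cannot expect $M$ and $N$ to be isometric in i), nor allow corners in ii). The closest earlier results restrict the form of the intertwining map: it is an order isomorphism in \cite{Ar,ABE}, and a Fourier integral operator in \cite{Zel}.

For $W_\pm$ and a non-trapping metric, Theorem~\ref{thm:main} i) may be anticipated from the sharpness of the $L^p$ estimates for Fourier integral operators, \cite{SSS}. The principle that $L^p$ bounds permit only affine changes of the frequency variable is also classical, see \cite{LO}. The difficulty is that an arbitrary $U$ has no known microlocal structure. We use instead that an operator bounded on $L^q$, $q<2$, cannot disperse a bump of width $h$. At frequency $1/h$ its kernel is therefore concentrated on a very small set. The intertwining relation then forces the two classical actions to agree for many pairs of points of this set. Matrices of squared Euclidean distances have rank at most $n+2$, and curvature is incompatible with this.

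Section~\ref{sec:exp} contains the short-time expansion of the propagator and the concentration argument. We apply them to metrics and obstacles in Section~\ref{sec:curved}, to potentials in Section~\ref{sec:slow}, and to compact manifolds in Section~\ref{sec:compact}. The theorems are assembled in Section~\ref{sec:proofs}, and three technical estimates are left to Section~\ref{sec:ests}.

\section{Propagator Expansions}\label{sec:exp}

Throughout, $h\to0$, possibly along a sequence, and $P=h^2H$. We write $\|Z\|$ for the operator norm on $L^2$ and
$$\|Z\|_h=h^{n/2}\|Z\|_{HS}$$
for the normalized Hilbert--Schmidt norm. Operators are identified with their kernels. If $U$ is an intertwining operator, the closed graph theorem gives a bounded $Z$ with $\mathbf 1_{(0,\infty)}(H)=UZ$. Hence
\begin{equation}\label{eq:lower}
\|\mathbf 1_{(0,\infty)}(H)v\|_2\les\|U^*v\|_2\les\|v\|_2 .
\end{equation}

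A \emph{cutoff} is an operator $A=\chi\,a(x,hD)\chi$ in a coordinate chart, where $a\in C_c^\infty(T^*M)$, $0\le a\le1$, and $\chi\in C_c^\infty(M)$ equals one near the projection of $\supp a$. We refer to \cite{Zw} for the semiclassical calculus. The operators $A$ and $A^*$ are uniformly bounded on each $L^q$, and
\begin{equation}\label{eq:cutoff}
\|A(\cdot,x)\|_q^q\les h^{-n(q-1)},\qquad \|A\|_h^2\to(2\pi)^{-n}\int a^2 .
\end{equation}
If $f\in C_c^\infty(\R)$ and $f(|\xi|_g^2)=1$ on $\supp a$, then
\begin{equation}\label{eq:energy}
\|f(P)A-A\|_h\to0 .
\end{equation}
Indeed, let $A_f$ be the operator with symbol $f(|\xi|_g^2)a$. If $f(\lambda)=(\lambda-\zeta)^{-1}$ with $\zeta\notin\R$, then $\|(P-\zeta)A_f-A\|_h\to0$, so $\|f(P)A-A_f\|_h\to0$. These functions span a dense subspace of $C_0(\R)$, and \eqref{eq:energy} follows. The argument uses only that $P+h^2\Delta_g$ is a potential tending to zero uniformly on $\supp\chi$.

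By a \emph{path} we mean a trajectory $\gamma(t)=(x(t),\xi(t))$ of the Hamiltonian $|\xi|_g^2$, with $\xi\ne0$, defined for $t$ near zero. In the setting of Theorem~\ref{thm:main} ii) we also allow a transversal reflection at time $0$, at a smooth point of $\partial M$. Let $r>0$ be small. For $x$ near $x(-r)$ and $x'$ near $x(r)$, let $\ell(x,x')$ be the length of the nearby geodesic, or reflected geodesic, from $x$ to $x'$. This is a smooth function. We need the following standard form of geometric optics.

\begin{lemma}\label{lem:wkb}
Let $\gamma$ be a path and $r>0$ sufficiently small. There are cutoffs $A$ and $A'$, supported in any prescribed neighborhoods of $\gamma(-r)$ and $\gamma(r)$, with $a'(\gamma(r))=1$, and an open interval $I\Subset(0,\infty)$ containing $2r$, such that uniformly for $t\in I$
\begin{equation}\label{eq:wkb}
e^{itP/h}A'=AK(t)^*+O(h)
\end{equation}
in both $\|\cdot\|$ and $\|\cdot\|_h$. Here $\|K(t)\|\les1$ and
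$$K(t;x',x)=h^{-n/2}e^{i\ell(x,x')^2/4th}k(t,x',x),$$
where $k$ and its $t$-derivatives are bounded uniformly in $h$.
\end{lemma}

\begin{proof}
Expand $A$ in the plane waves of a chart. For small $r$, the eikonal equation with initial phase $x\cdot\xi$ has a smooth solution along the path. In the reflected case so does the equation for the reflected phase, which has the same boundary values and the opposite normal derivative. Solving the transport equations and cutting off near the path gives an operator $Y(t)$ with values in the domain of $H$, such that $Y(0)=A+O(h^\infty)$ and $(ih\partial_t+h^2\Delta_g)Y=O(h^\infty)$. See \cite[Chapter~10]{Zw}, and \cite[Section~24.2]{Ho} for transversal reflection.

Since $h^2V=O(h^2)$ near the path, Duhamel's formula gives $e^{-itP/h}A=Y(t)+O(h)$ in both norms, whatever $H$ is elsewhere. Put $K(t)=A'^*Y(t)$. The endpoints are not conjugate, so stationary phase in $\xi$ gives the stated kernel. The critical value of the phase is the action $\ell^2/4t$.

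The same construction backwards in time shows that $e^{itP/h}A'$ is microlocalized, up to $O(h)$, in the image of $\supp a'$ under the flow at time $-t$. Take $a=1$ near $\gamma(-r)$, and take $\supp a'$ and $I$ so small that $a=1$ near this image. Then $e^{itP/h}A'=AA^*e^{itP/h}A'+O(h)$, which gives \eqref{eq:wkb}.
\end{proof}

The next lemma converts an $L^q$ bound into a correlation between two propagators. Here $M$ and $N$ are two manifolds, and $z=(x,y)$, $z'=(x',y')$ are points of $M\times N$. Fix $\rho\in C_c^\infty(I)$ with $\rho\ge0$ and $\int\rho=1$.

\begin{lemma}\label{lem:key}
Let $1\le q<2$ and $\Lambda=\Lambda(h)\ge1$. Suppose that $G,G':L^2(M)\to L^2(N)$ satisfy $\|G\|_h\les1$, $\|G'\|_h\approx1$ and
\begin{equation}\label{eq:Lq}
\iint\big(|G(y,x)|^q+|G'(y,x)|^q\big)\,dx\,dy\les\Lambda^qh^{-n(q-1)}.
\end{equation}
Suppose that $K_1(t)$ and $K_2(t)$ have bounded kernels for each $h$, that $\|K_j(t)\|\les1$, and that
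\begin{equation}\label{eq:conj}
\sup_{t\in I}\|G'-K_2(t)GK_1(t)^*\|_h\to0 .
\end{equation}
Put $dm_h=h^n|G|^2dx\,dy$, $dm_h'=h^n|G'|^2dx\,dy$ and
$$J(z,z')=h^n\int\rho(t)K_2(t;y',y)\overline{K_1(t;x',x)}\,dt .$$
Then for small $h$
\begin{equation}\label{eq:key}
\iint|J(z,z')|\,dm_h(z)\,dm_h'(z')\gtrsim\Lambda^{-2q/(2-q)}.
\end{equation}
The constant depends only on $q$ and the implied constants in the hypotheses.
\end{lemma}

\begin{proof}
Let $u$ be the kernel $G$ restricted to the set where $|G|>\theta h^{-n}$, and define $u'$ likewise. By \eqref{eq:Lq},
$$\|G-u\|_h^2+\|G'-u'\|_h^2\les h^n(\theta h^{-n})^{2-q}\Lambda^qh^{-n(q-1)}=\theta^{2-q}\Lambda^q.$$
Take $\theta=c\Lambda^{-q/(2-q)}$ with a small constant $c$. By \eqref{eq:conj} and the bounds on $\|K_j\|$, for small $h$ and all $t\in I$,
$$\mathrm{Re}\,h^n\la K_2(t)uK_1(t)^*,u'\ra_{HS}\ge\tfrac12\|G'\|_h^2\gtrsim1.$$
Integration against $\rho$ gives $\iint|J(z,z')||u(z)||u'(z')|\,dz\,dz'\gtrsim1$. Finally, $|u|\le\theta^{-1}h^n|G|^2$ and $|u'|\le\theta^{-1}h^n|G'|^2$.
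\end{proof}

We bound $J$ from above by the following estimates, proved in Section~\ref{sec:ests}.

\begin{lemma}\label{lem:osc}
For $b$ in a bounded subset of $C_c^\infty(I)$, $\alpha\in\R$ and $|\beta|\ge1$,
$$\Big|\int e^{i\alpha/t}b(t)\,dt\Big|\les\la\alpha\ra^{-1},\qquad
\Big|\int e^{i(\alpha/t+\beta t)}b(t)\,dt\Big|\les|\beta|^{-1/2}.$$
\end{lemma}

From now on we fix a real $f\in C_c^\infty((0,\infty))$ that equals one near $1$.

\section{The curved case}\label{sec:curved}

Here we show that curvature, of the metric or of the boundary, makes the $L^q$ norm of $U^*$ grow like a power of the frequency.

\begin{prop}\label{prop:curved}
Suppose that $g$ is not flat, or that, in the setting of Theorem~\ref{thm:main} ii), the second fundamental form is nonzero at a smooth boundary point. Then every intertwining operator satisfies
$$\|f(h^2H_0)U^*\|_{L^q\to L^q}\gtrsim h^{-c_n(\frac1q-\frac12)}$$
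for $1\le q<2$ and small $h$.
\end{prop}

Necessarily $n\ge2$. In local coordinates put
$$L_0=1,\qquad L_j=\partial_j\ \ (1\le j\le n),\qquad L_{n+1}=\partial_1^2,\qquad L_{n+2}=\partial_1\partial_2,$$
and let $L_j'$ be the same operators acting in $x'$. For a smooth function $F(x,x')$ define
$$\cD F=\det\big(L_iL_j'F\big)_{0\le i,j\le n+2}.$$
If $\cD F\ne0$, then $F$ can rarely agree with a squared Euclidean distance, no matter how the points are matched. The proof is deferred to Section~\ref{sec:ests}.

\begin{lemma}\label{lem:det}
Suppose $\cD F(\bar x,\bar x')\ne0$. There are neighborhoods $\cO$ of $\bar x$ and $\cO'$ of $\bar x'$ with the following property. If $m$ and $m'$ are measures on $\cO\times\R^n$ and $\cO'\times\R^n$ whose first marginals have densities $\les1$, then for all $\delta>0$
$$(m\times m')\big\{\,|F(x,x')-|y-y'|^2|\le\delta\,\big\}\les\delta^{c_n}.$$
If $m,m'$ are finite and their first marginals are only absolutely continuous, the set where $F(x,x')=|y-y'|^2$ has measure zero.
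\end{lemma}

\begin{lemma}\label{lem:rank}
Let $\gamma$ be a path. Suppose that the curvature tensor is nonzero at $x(0)$, or that $\gamma$ is reflected at a point where the second fundamental form is nonzero. Then, in suitable coordinates, $\cD(\ell^2)(x(-r),x(r))\ne0$ for all small $r>0$.
\end{lemma}

\begin{proof}
The function $|x-x'|^2$ is a nondegenerate bilinear form in the vectors $(1,x,|x|^2)$ and $(1,x',|x'|^2)$. Applying $L_0,\dots,L_{n+1}$ to the first vector gives an invertible triangular matrix, while $L_{n+2}$ annihilates it. So the matrix $(L_iL_j'|x-x'|^2)$ has an invertible upper left block of size $n+2$, and its last row and column vanish.

In the first case, take normal coordinates at $x(0)$ in which the plane of $e_1,e_2$ has sectional curvature $\kappa\ne0$. Then $\ell=d_g$. For $x,x'$ in that plane,
$$d_g(x,x')^2=|x-x'|^2-\tfrac\kappa3(x_1x_2'-x_2x_1')^2+O\big((|x|+|x'|)^5\big).$$
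For general $x,x'$ the same expansion holds with a quartic term that is quadratic in each of $x$ and $x'$. At the origin this term changes only the entry $i=j=n+2$, which becomes $2\kappa/3$. Thus $\cD(d_g^2)\ne0$ near $(0,0)$.

In the second case, place $x(0)$ at the origin and write $x=(w,\tau)$, where $\tau=x_2$ is the normal coordinate. Locally $M=\{\tau>Q(w)+O(|w|^3)\}$ for a quadratic form $Q$, and we may assume $Q(e_1)\ne0$. The function $\ell_r(x,x')=r^{-1}\ell(rx,rx')$ is the critical value in $v$ of
$$|x-(v,\psi_r(v))|+|x'-(v,\psi_r(v))|,\qquad\psi_r=rQ+O(r^2).$$
For $r=0$ the critical point is $v_0=(\tau'w+\tau w')/(\tau+\tau')$. It is nondegenerate, and $\ell_0=|x-(w',-\tau')|$. Differentiating the critical value in $r$ gives $\partial_r\ell_r|_{r=0}=-2Q(v_0)(\tau+\tau')/\ell_0$. Hence, with all derivatives,
$$\ell_r^2=\ell_0^2-4r\,\frac{Q(\tau'w+\tau w')}{\tau+\tau'}+O(r^2).$$
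The first paragraph applies to $\ell_0^2$ as well. So the last row and column of $(L_iL_j'\ell_r^2)$ are $O(r)$, and their common entry is
$$-16r\,Q(e_1)\,\tau\tau'(\tau+\tau')^{-3}+O(r^2).$$
At the points $r^{-1}x(\mp r)$, which do not depend on $r$, it follows that $\cD(\ell_r^2)=cr+O(r^2)$ with $c\ne0$. Rescaling multiplies $\cD$ by a power of $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curved}]
Take a path as in Lemma~\ref{lem:rank} with $|\xi|_g=1$, and a small $r$. Take $A,A',K$ from Lemma~\ref{lem:wkb}, supported over the neighborhoods that Lemma~\ref{lem:det} provides for $F=\ell^2$, and with $f(|\xi|_g^2)=1$ on $\supp a'$. Put
$$T=f(h^2H_0)U^*=U^*f(P),\quad G=TA,\quad G'=TA',\quad\Lambda=1+\|T\|_{L^q\to L^q}.$$
We may assume $\Lambda<\infty$. By \eqref{eq:cutoff} we have \eqref{eq:Lq}, and also $\int|G(y,x)|^2dy\les h^{-n}$, with the same bound for $G'$. Thus $m_h$ and $m_h'$ have first marginals of bounded density. By \eqref{eq:lower} and \eqref{eq:energy}, $\|G'\|_h\approx1$. The intertwining relation and \eqref{eq:wkb} give
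$$G'=e^{ith\Delta}Te^{itP/h}A'=e^{ith\Delta}GK(t)^*+O(h)$$
in the norm $\|\cdot\|_h$. So Lemma~\ref{lem:key} applies with $K_1=K$ and $K_2=e^{ith\Delta}$, whose kernel is $(4\pi ith)^{-n/2}e^{i|y-y'|^2/4th}$. By Lemma~\ref{lem:osc},
$$|J(z,z')|\les\big\la h^{-1}\big(\ell(x,x')^2-|y-y'|^2\big)\big\ra^{-1}.$$
A dyadic decomposition and Lemma~\ref{lem:det} now yield
$$\Lambda^{-2q/(2-q)}\les\sum_{j\ge0}2^{-j}(2^jh)^{c_n}\les h^{c_n},$$
which is the claim.
\end{proof}

\section{Slowly decaying potentials}\label{sec:slow}

A potential that violates Theorem~\ref{thm:main} iii) can be rescaled so that it looks, in the weak sense, like a large constant. In this section we exclude that situation.

\begin{prop}\label{prop:slow}
Let $H_k=-\Delta+\lambda_kw_k$ act on open sets $M_k\subset\R^n$, where $\lambda_k\to\infty$. Suppose that each ball of $\R^n$ lies in $M_k$ for large $k$, and that on it the $w_k$ are eventually uniformly bounded and converge weak-$*$ to a constant $w_\infty\ne0$. Let $U_k$ be intertwining operators for $H_k$ satisfying \eqref{eq:lower} uniformly. Then $\sup_k\|U_k\|_{L^p\to L^p}=\infty$ for every $p>2$.
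\end{prop}

Weak convergence suffices because of the following lemma, which is proved in Section~\ref{sec:ests}. It is a form of the velocity averaging of \cite{GLPS}.

\begin{lemma}\label{lem:avg}
Let $P$ be self-adjoint. Suppose that on each ball, for small $h$, it acts on test functions as $-h^2\Delta+hw_h$, where the $w_h$ are uniformly bounded and converge weak-$*$ to a constant $c$. Let $A$ be a cutoff, $I$ a bounded interval, and let $\chi\in C_c^\infty(\R^n)$ equal one on a sufficiently large ball. Then
$$\sup_{t\in I}\|e^{itP/h}A-e^{itc}\chi e^{-ith\Delta}A\|_h\to0 .$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Suppose the norms are bounded, and let $q=p'$. Take $A,A',K,I$ from Lemma~\ref{lem:wkb} for the free Laplacian and a straight path with $|\xi|=1$, arranging that $f(|\xi|^2)=1$ on $\supp a'$. Fix a large number $\beta$ and put $h=\beta/\lambda_k$, so that
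$$P=h^2H_k=-h^2\Delta+h\beta w_k .$$
Let $T=f(h^2H_0)U_k^*$, $G=TA$ and $G'=TA'$. As in the previous section, $\|G\|_h\les1$, $\|G'\|_h\approx1$ for large $k$, and \eqref{eq:Lq} holds with $\Lambda=1$. The constants do not depend on $\beta$. By Lemma~\ref{lem:avg} and \eqref{eq:wkb},
$$G'=e^{ith\Delta}Te^{itP/h}A'=e^{it\beta w_\infty}e^{ith\Delta}GK(t)^*+o(1)$$
in the norm $\|\cdot\|_h$. Apply Lemma~\ref{lem:key} with $K_1=e^{-it\beta w_\infty}K$ and $K_2=e^{ith\Delta}$. The phase in the integral defining $J$ is
$$\frac{|y-y'|^2-|x-x'|^2}{4th}+\beta w_\infty t,$$
so $|J|\les\beta^{-1/2}$ everywhere by Lemma~\ref{lem:osc}. Now \eqref{eq:key} gives $1\les\beta^{-1/2}$, which is false for large $\beta$.
\end{proof}

\section{The compact case}\label{sec:compact}

Let $M$ and $N$ be as in either part of Theorem~\ref{thm:compact}. Replacing $S$ by $(S^{-1})^*$ if necessary, we may assume that $S$ is an isomorphism on $L^q$ with $1<q<2$. It maps each eigenspace onto the eigenspace with the same eigenvalue, so the dimensions of $M$ and $N$ agree by Weyl's law. Put
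$$P_M=-h^2\Delta_M,\qquad P_N=-h^2\Delta_N,\qquad T=Sf(P_M),$$
and let $\Pi_M,\Pi_N$ be the spectral projections of $P_M,P_N$ onto $\supp f$. We use two standard consequences of the Gaussian heat kernel bounds: $f(P_M)$ and $f(P_N)$ are uniformly bounded on $L^q$, and the kernels of $\Pi_M,\Pi_N$ are $O(h^{-n})$. In particular $\|T\|_{L^q\to L^q}\les1$. We do not know that $\|T\|\les1$, and the next lemma takes the place of that bound.

\begin{lemma}\label{lem:ui}
For operators with $\|Q\|\les1$,
\begin{equation}\label{eq:ui}
\|T^*Q\|_h\les\|\Pi_NQ\|_h^{2/q'},\qquad\|TQ\|_h\les\|\Pi_MQ\|_h^{2/q'} .
\end{equation}
In particular $\|T\|_h\les1$. Moreover, $\|TA\|_h\gtrsim1$ for every cutoff with $a\not\equiv0$ and $f(|\xi|_g^2)=1$ on $\supp a$.
\end{lemma}

\begin{proof}
Let $(e_j)$ be an orthonormal basis and $\sigma=(\sum|\Pi_NQe_j|^2)^{1/2}$. Then $\|\sigma\|_\infty\les h^{-n/2}$ and $\|\sigma\|_2=h^{-n/2}\|\Pi_NQ\|_h$. The operator $T^*=T^*\Pi_N$ is bounded on $L^{q'}$. By H\"older's inequality and the Marcinkiewicz--Zygmund theorem,
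$$\|T^*Q\|_{HS}\les\Big\|\Big(\sum|T^*Qe_j|^2\Big)^{1/2}\Big\|_{q'}\les\|\sigma\|_{q'}\les h^{-n/2}\|\Pi_NQ\|_h^{2/q'}.$$
If $T=Z|T|$ is the polar decomposition, then $Z=Z\Pi_M$ and $\|TQ\|_h=\|T^*ZQ\|_h$. This gives the second bound. The operator $T'=S^{-1}f(P_N)$ also satisfies $\|T'\|_h\les1$, and $T'T=f(P_M)^2$. Hence, by \eqref{eq:energy},
$$1\les\|f(P_M)A\|_h^2=h^n\tr(A^*T'TA)\les\|TA\|_h,$$
as claimed.
\end{proof}

The functions $h^{n/2}T(y,x)$ and $h^{1+n/2}\nabla T(y,x)$ are bounded in $L^2(M\times N)$, and $(\Delta_x-\Delta_y)T=0$. Pass to a sequence along which $h^{n/2}T$ has a semiclassical defect measure $\mu$ on $T^*M\times T^*N$, see \cite[Chapter~5]{Zw}. We reverse the sign of the covector $\xi$ on $M$. Then $\mu$ is supported where $|\xi|=|\eta|$, and it is invariant under the product of the two geodesic flows as long as neither trajectory reaches a boundary. For cutoffs $A$ on $M$ and $B$ on $N$,
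\begin{equation}\label{eq:mu}
h^n|B^*TA|^2\,dx\,dy\ \text{ converges weakly to the projection of }\ a^2b^2\mu .
\end{equation}
The projection $m$ of $\mu$ to $M\times N$ is the weak limit of $h^n|T|^2dx\,dy$.

Apply \eqref{eq:ui} to cutoffs whose symbols have support of small volume. This shows that both marginals of $\mu$ are absolutely continuous. Applying it to the indicator function of a thin boundary strip shows that no mass is lost at a boundary. The last claim of Lemma~\ref{lem:ui} then gives
\begin{equation}\label{eq:full}
m(\cO\times N)>0\quad\text{for every nonempty open }\cO\subset M .
\end{equation}

\begin{prop}\label{prop:match}
Let $\gamma$ and $\tilde\gamma$ be paths in $M$ and $N$, with length functions $\ell_M$ and $\ell_N$. Let $r$ be small, and suppose $(\gamma(r),\tilde\gamma(r))\in\supp\mu$. Then the set of $(z,z')$ in any given neighborhood of the endpoints for which $\ell_M(x,x')=\ell_N(y,y')$ has positive $m\times m$ measure.
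\end{prop}

\begin{proof}
Lemma~\ref{lem:wkb} provides $A,A',K_1$ on $M$ and $B,B',K_2$ on $N$. Put $G=B^*TA$ and $G'=B'^*TA'$. Then \eqref{eq:Lq} holds with $\Lambda=1$, and $\|G'\|_h\approx1$ by \eqref{eq:mu}. Since $\|T\|_h\les1$, the operator norm version of \eqref{eq:wkb} gives
$$G'=(e^{itP_N/h}B')^*\,T\,(e^{itP_M/h}A')=K_2(t)GK_1(t)^*+O(h)$$
in the norm $\|\cdot\|_h$. By Lemmas~\ref{lem:key} and \ref{lem:osc}, there is $c>0$ such that for each $\delta>0$ and all small $h$,
$$(m_h\times m_h')\{|\ell_M^2-\ell_N^2|\le\delta\}\ge c .$$
These sets are closed. The measures $m_h,m_h'$ have fixed compact supports, and their weak limits are at most $m$ by \eqref{eq:mu}. Let $h\to0$ and then $\delta\to0$.
\end{proof}

For paths without reflection, the conclusion produces an isometry.

\begin{lemma}\label{lem:iso}
Let $\nu$ be a finite measure on $M\times N$ with absolutely continuous first marginal. Let $E$ be the set of $(z,z')$ with $0<d_M(x,x')=d_N(y,y')<r_0$, where $r_0$ is less than both injectivity radii. (For domains use the Euclidean distance and any $r_0$.) Suppose $(\nu\times\nu)(E)>0$.

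Then there are a local diffeomorphism $\varphi$ and a Borel set $X$ such that $\varphi^*g_N=g_M$ on $X$ and the graph of $\varphi|_X$ has positive $\nu$ measure. If the metrics are analytic, so is $\varphi$. If they are Euclidean, $\varphi$ can be taken to be a rigid motion.
\end{lemma}

\begin{proof}
Let $E_z=\{z':(z,z')\in E\}$ and $Z_0=\{z:\nu(E_z)>0\}$. Take any $Z\subset Z_0$ of positive measure. For $z\in Z$ and $\nu^n$-almost every $(z_1,\dots,z_n)\in E_z^n$, the covectors $\partial_xd_M(x,x_i)$ are independent, by absolute continuity. By Fubini's theorem we can fix $z_1,\dots,z_n$ such that, for a positive measure set of $z\in Z$, these covectors are independent and
$$d_M(x,x_i)=d_N(y,y_i),\qquad i=1,\dots,n.$$
Locally these equations can be solved as $x=\Psi(y)$, with $\Psi$ smooth, and analytic if the metrics are. The critical values of $\Psi$ form a null set by Sard's theorem, so $d\Psi(y)$ is invertible at almost all of these points $z$. Thus a positive part of $Z$ lies on the graph of a local diffeomorphism. By exhaustion, countably many such graphs cover almost all of $Z_0$.

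Since $E$ is symmetric, almost all of it lies in $Z_0\times Z_0$. So there are local diffeomorphisms $\varphi,\psi$ such that a positive part of $E$ lies in the product of their graphs. On this part
\begin{equation}\label{eq:dist}
d_N(\varphi(x),\psi(x'))=d_M(x,x'),
\end{equation}
and the measure is absolutely continuous with respect to $dx\,dx'$. A smooth function vanishes to infinite order at almost every point of its zero set, so we may differentiate \eqref{eq:dist}. The derivative in $x$ shows that $(d\varphi(x)^T)^{-1}$ maps the unit covector $\partial_xd_M(x,x')$ to a unit covector. For almost every $x$ involved, this holds for a set of $x'$ of positive volume. A quadratic form that vanishes on a cone of positive measure is zero, so $d\varphi(x)$ is an isometry.

In the Euclidean case, differentiating the square of \eqref{eq:dist} gives
$$d\varphi(x)^T(\varphi(x)-\psi(x'))=x-x',\qquad d\varphi(x)^Td\psi(x')=I .$$
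Fix $x'$ for which these hold on a set of $x$ of positive measure for $\nu$. On that set $d\varphi(x)$ is the constant orthogonal matrix $O=d\psi(x')$, and $\varphi(x)=\psi(x')+O(x-x')$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:compact}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q=p'$. By duality, the hypothesis gives
$$\|f(h^2H_0)U^*\|_{L^q\to L^q}\les h^{-s}.$$
Since $\frac1q-\frac12=\frac12-\frac1p$, Parts i) and ii) follow from Proposition~\ref{prop:curved}.

Suppose Part iii) fails for some $\delta$. Then there are balls $B(x_k,R_k)$ on which $E_k=\|V\|_\infty$ satisfies $R_k^2E_k\to\infty$, while the mean of $V$ has modulus at least $\delta E_k$. Let $v_k=E_k^{-1}V(x_k+R_k\,\cdot)$ on the unit ball, extended by zero. A subsequence converges weak-$*$ to a function $v$ with nonzero mean. Choose a Lebesgue point $x_*$ of $v$ in the open unit ball with $w_\infty=v(x_*)\ne0$.

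The weak-$*$ topology on bounded subsets of $L^\infty(\R^n)$ is metrizable. So if $r_k\to0$ slowly enough, then
$$v_k(x_*+r_k\,\cdot)\to w_\infty\ \text{ weak-}*,\qquad\lambda_k:=r_k^2R_k^2E_k\to\infty .$$
Conjugate $H$, $H_0$ and $U$ by the map $x\mapsto x_k+R_kx_*+r_kR_kx$, and multiply the Hamiltonians by $r_k^2R_k^2$. This changes neither the $L^p$ norm of $U$ nor the constants in \eqref{eq:lower}. The resulting sequence contradicts Proposition~\ref{prop:slow}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
The wave operators are complete and the positive spectrum of $H$ is absolutely continuous, so $W_\pm$ are intertwining operators. By Theorem~\ref{thm:main}, each of the three statements implies that $g$ is flat. In that case there is an isometry of $(\R^2,g)$ onto the Euclidean plane. It is a rigid motion outside a large disc, and we may take it to be the identity there. It reduces $H$ and $W_\pm$ to the Euclidean case.

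There \cite[Theorem~1.1]{Y3} applies. It states that if $\la x\ra^2V\in L^{4/3}$ and $\la x\ra^{\sigma}V\in L^1$ for some $\sigma>8$, then $W_\pm$ are bounded for $1<p<\infty$ in the absence of p-wave resonances, and unbounded for $2<p<\infty$ in their presence. A bound for $p=\infty$ would imply one for these exponents by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We identify vectors with covectors, and begin with an observation. If $\varphi$ is a local diffeomorphism, then
\begin{equation}\label{eq:tangent}
\eta=d\varphi(x)\xi\quad\text{for $\mu$-almost every point with }y=\varphi(x).
\end{equation}
Indeed, each orbit of the product flow meets the exceptional set at isolated times, so invariance and Fubini's theorem show that this set is null.

For Part i), let $\cO\subset M$ be a small ball. By \eqref{eq:full}, $\supp\mu$ contains a point over $\cO$ with $\xi\ne0$, and hence its orbit. By Proposition~\ref{prop:match}, Lemma~\ref{lem:iso} applies to the restriction of $m$ to $\cO\times N$. At a density point $x\in\cO$ of the resulting set $X$, we have $\varphi^*g_N=g_M$ to infinite order. This proves the first assertion for a dense set of $x$. It follows for all $x$ by compactness of the two orthonormal frame bundles.

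In the analytic case $\varphi$ is a local isometry near $x$, so it extends to an isometry of the universal covers, \cite[Section~VI.6]{KN}. Use it to write $M=\Gamma_1\backslash\widetilde M$ and $N=\Gamma_2\backslash\widetilde M$, and let $\widehat M=(\Gamma_1\cap\Gamma_2)\backslash\widetilde M$. The natural map $T^*\widehat M\to T^*M\times T^*N$ commutes with the flows, and its image has positive $\mu$ measure by \eqref{eq:tangent}. It is injective away from the fixed points of the countably many nontrivial isometries in $\Gamma_2\Gamma_1$, which form a null set. So the part of $\mu$ on the image lifts to a finite, nonzero, invariant and absolutely continuous measure on $T^*\widehat M$.

If the curvature is negative, Hopf's argument (see the appendix of \cite{Bal}) shows that an integrable invariant function on a cosphere bundle of $\widehat M$ is constant along almost all stable and unstable leaves, and hence constant. Therefore $\widehat M$ has finite volume, and it is a finite cover of both $M$ and $N$.

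For Part ii), the same use of Proposition~\ref{prop:match} and Lemma~\ref{lem:iso} gives a rigid motion whose graph has positive $m$ measure. After moving $N$, we may assume that it is the identity. By \eqref{eq:tangent}, $\mu$ gives positive mass to the set of points $(x,\xi;x,\xi)$ with $x\in M\cap N$.

Suppose that $\partial M\ne\partial N$. Both are compact connected analytic hypersurfaces. So their intersection has zero surface measure, as does the set where either second fundamental form vanishes. Follow the line through $(x,\xi)$ backwards until it first meets $\partial M\cup\partial N$. The marginals of $\mu$ are absolutely continuous. We can therefore choose $(x,\xi;x,\xi)\in\supp\mu$, with $\xi\neq0$, such that the line there meets only one of the two boundaries, transversally, at a point with nonzero second fundamental form.

Say this boundary is $\partial M$. Let $\gamma$ be the path in $M$ reflected at that point into our line, and $\tilde\gamma$ the straight path through it in $N$. By invariance, $(\gamma(r),\tilde\gamma(r))\in\supp\mu$ for small $r>0$. Proposition~\ref{prop:match} shows that $\ell_M(x,x')=|y-y'|$ on a set of positive $m\times m$ measure in every neighborhood of the endpoints. This contradicts Lemmas~\ref{lem:rank} and \ref{lem:det}. If the boundary is $\partial N$, exchange the roles of $x$ and $y$ in Lemma~\ref{lem:det}. Hence $\partial M=\partial N$, and $M=N$.
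\end{proof}

We close with the limitations of the argument. The constant $c_n$ is surely not optimal; the estimates of \cite{SSS} suggest that in the plane the true value is $1$. Theorem~\ref{thm:main} says nothing about bounds for $U$ on $L^p$ with $p<2$ alone, because these do not prevent $U^*$ from dispersing a bump over a large region. Finally, the theorem does not assert that dispersive estimates fail for $H$. It shows that when they hold they cannot be transferred from $H_0$ by an $L^p$ bounded intertwining operator.

\section{Integral estimates}\label{sec:ests}

It remains to prove Lemmas~\ref{lem:osc}, \ref{lem:det} and \ref{lem:avg}.

\begin{proof}[Proof of Lemma~\ref{lem:osc}]
The first bound follows from one integration by parts. For the second, if $|\alpha|\le c|\beta|$ with $c$ small, the derivative of the phase is monotone and of size at least $|\beta|/2$ on $I$. Otherwise the second derivative $2\alpha t^{-3}$ has size $\gtrsim|\beta|$. Van der Corput's lemma applies in both cases.
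\end{proof}

The next proof combines the rank condition behind the Cayley--Menger determinant with the usual count of complete bipartite subgraphs by H\"older's inequality.

\begin{proof}[Proof of Lemma~\ref{lem:det}]
We may assume $\delta\le1$. Let $k=n+3$, and consider the function of $2k$ points
$$\Theta(x_0,\dots,x_{n+2};x_0',\dots,x_{n+2}')=\det\big(F(x_i,x_j')\big).$$
Apply $L_i$ in the variable $x_i$ and $L_j'$ in the variable $x_j'$, for all $i$ and $j$, and evaluate at $x_i=\bar x$, $x_j'=\bar x'$. By multilinearity the result is $\cD F(\bar x,\bar x')\ne0$. This derivative has order $2n+8$, so some directional derivative of that order is nonzero. Choose balls $\cO,\cO'$ such that it stays bounded away from zero on $\cO^k\times\cO'^k$. The one-dimensional sublevel set estimate, \cite{CCW}, applied on lines in this direction, gives
\begin{equation}\label{eq:sub}
\big|\{|\Theta|\le C\delta\}\big|\les\delta^{1/(2n+8)} .
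\end{equation}

Let $E$ be the set in the statement. Let $\mathcal E$ be the set of $2k$-tuples such that $(z_i,z_j')\in E$ for all $i,j$. The masses of $m$ and $m'$ are $O(1)$, so H\"older's inequality gives
$$(m\times m')(E)^k\les\int m\{z:(z,z')\in E\}^k\,dm'(z')=\int m'\Big(\bigcap_iE_{z_i}\Big)\,dm^k .$$
A second application gives
$$(m\times m')(E)^{k^2}\les\int m'\Big(\bigcap_iE_{z_i}\Big)^kdm^k=(m^k\times m'^k)(\mathcal E).$$
On $\mathcal E$, the bounded matrix $(F(x_i,x_j'))$ is within $O(\delta)$ of $(|y_i-y_j'|^2)$, which has rank at most $n+2<k$. Thus $|\Theta|\les\delta$ there. This condition involves only the points $x_i,x_j'$. The bound on the marginals and \eqref{eq:sub} therefore give $(m\times m')(E)^{k^2}\les\delta^{1/(2n+8)}$, which is the first claim.

For the second claim, restrict $m$ and $m'$ to the sets where the marginal densities are at most $C$. Let $\delta\to0$, and then $C\to\infty$.
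\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
Subtracting $hc$ from $P$, we may assume $c=0$. We also replace $t$ by $-t$. Let $w=w_h\mathbf 1_{\supp\chi}$. These functions are bounded, have fixed compact support and tend to zero weakly, so $\|w\|_{H^{-1/2}}\to0$. Put
$$F(t)=e^{ith\Delta}A,\qquad Z(t)=-i\int_0^te^{i(t-s)h\Delta}wF(s)\,ds .$$
For a suitable $\psi\in C_c^\infty$ we have $A=\psi(hD)A+O(h^\infty)$. Using $\|A\|\les1$, and computing the Hilbert--Schmidt norm of the remaining factor on the Fourier side, we find
$$\|\la hD\ra Z(t)\|_h^2\les\iint\frac{\la\xi+h\eta\ra^2\,|\psi(\xi)|^2\,|\widehat w(\eta)|^2}{\la2\xi\cdot\eta+h|\eta|^2\ra^2}\,d\xi\,d\eta+O(h^\infty).$$
If $h|\eta|\le C$, integrating first in the direction of $\eta$ bounds the $\xi$-integral by a multiple of $\la\eta\ra^{-1}|\widehat w(\eta)|^2$. If $h|\eta|>C$ with $C$ large, the quotient of the two brackets is $O(|\eta|^{-2})$. Hence
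$$\|\la hD\ra Z(t)\|_h\les\|w\|_{H^{-1/2}}+O(h^\infty)\to0 .$$

The operator $Y=\chi(F+Z)$ takes values in compactly supported $H^2$ functions, which belong to the domain of $P$. It satisfies $Y(0)=A$ and
$$(i\partial_t-P/h)Y=h[\Delta,\chi](F+Z)-\chi wZ .$$
The term $h[\Delta,\chi]F$ is $O(h^\infty)$, because the free trajectories from $\supp a$ stay in the interior of $\{\chi=1\}$. The other terms are $O(\|\la hD\ra Z\|_h)$. By Duhamel's formula $\|e^{-itP/h}A-Y(t)\|_h\to0$. Since $\|Y-\chi F\|_h\to0$ as well, the lemma follows.
\end{proof}

\end{document}
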